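\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bN}{\mathbf N}
\newcommand{\bK}{\mathbf K}
\newcommand{\bh}{\mathbf h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

\begin{document}
\begin{center}
{\Large\bf Planar Coulomb gases without charge symmetry:\\ thermodynamic limit and equation of state}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
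In a planar gas of ions, both the attraction of opposite charges and the entropy are logarithmic in the distance. There is therefore a critical temperature at which point ions collapse. For charges $\pm1$, the thermodynamic limit above this temperature has been known since the 1970s, and the formation of dipoles below it was proved recently. For unequal charges, the electrostatic inequality behind these results does not reach the critical temperature.

We treat any finite set of real charges. We prove that the free energy of point ions has a thermodynamic limit, independent of the container, exactly when $\beta q_+q_-<2$, where $q_+$ and $-q_-$ are the extreme charges. For charged hard discs we find the low density equation of state at every temperature. It is the value of a linear program over the ways of grouping the ions into clusters. For two species the program is solved by Euclid's algorithm, and it has infinitely many break points if the ratio of the charges is irrational.
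\end{abstract}

\section{Introduction}
The subject of this paper is the system of charges $e_1,\dots,e_N$ at points $x_1,\dots,x_N\in\R^2$, with energy
\begin{equation}\label{H}
H=-\sum_{i<j}e_ie_j\log|x_i-x_j| .
\end{equation}
Each ion belongs to one of $n$ species, whose charges $q_1,\dots,q_n$ are real numbers of both signs. We put $q_+=\max q_a$ and $q_-=-\min q_a$. If there are $N_a$ ions of species $a$ in a container $D$, the partition function at inverse temperature $\beta>0$ is
\begin{equation}\label{Z}
Z_\eps(\bN,D)=\frac1{N_1!\cdots N_n!}\int_{D^N}e^{-\beta H}\prod_{i<j}1_{\{|x_i-x_j|\ge\eps\}}\,dx ,\qquad \bN=(N_1,\dots,N_n).
\end{equation}
We speak of \emph{point ions} if $\eps=0$ and of \emph{hard discs} if $\eps>0$.

The first question about this system is whether $|D|^{-1}\log Z_\eps$ has a limit $s_\eps(\rho)$ as $D$ grows and $\bN/|D|$ tends to a neutral vector of densities $\rho$. The second is to find the pressure
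\begin{equation}\label{p}
\beta p_\eps(\rho)=\frac{d}{dv}\Big[v\,s_\eps(\rho/v)\Big]_{v=1}.
\end{equation}
The function in brackets will be concave, and our statements hold for both one-sided derivatives.

\subsection{The symmetric case}
Let the charges be $\pm1$, and let $|\rho|$ be the total density. Scaling predicts $\beta p_0=(1-\beta/4)|\rho|$ \cite{SP}. Hauge and Hemmer \cite{HH} observed that point ions collapse at $\beta=2$. They argued that for $\beta\ge2$ small discs form an ideal gas of neutral pairs, so that $\beta p_\eps\to|\rho|/2$.

For $\beta<2$, stability and the thermodynamic limit were proved by Fr\"ohlich \cite{F} and by Gunson and Panta \cite{GP}. Lebl\'e, Serfaty and Zeitouni \cite{LSZ} added a large deviation principle. For $\beta\ge2$, Boursier and Serfaty \cite{BS} proved that smeared charges form dipoles, and expanded the free energy as the smearing radius tends to zero.

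The proofs in \cite{GP,LSZ,BS} start from Onsager's smearing argument \cite{O}. For neutral configurations it gives $e^{-\beta H}\le C^N\prod_i\delta_i^{-\beta e_i^2/2}$, where $\delta_i$ is the distance from $x_i$ to its nearest neighbour, truncated at $1$.

\subsection{The case of unequal charges}
In general the last product is integrable only if $\beta(q_+^2+q_-^2)<4$. The physics literature takes the range of stability to be $\beta q_+q_-<2$; see \cite{HV}, and \cite{S} for a formal exact solution with charges in the ratio $2:1$. Andreasson and Svensson \cite{AS} recently characterized the finiteness of the partition function for a \emph{fixed} number of ions on the sphere. They deduced this threshold for two species, and left its value for general charges open. To our knowledge, neither a bound uniform in $N$ nor the thermodynamic limit was known in the full range.

For $m\in\R^n$ write $Q(m)=\sum q_am_a$ and $|m|=\sum|m_a|$. Let $\cN$ be the set of $\rho\in(0,\infty)^n$ with $Q(\rho)=0$, and let $\bh=(1-\beta q_a^2/4)_{a\le n}$.

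\begin{theorem}\label{T1}
Assume that $\eps>0$, or that $\eps=0$ and $\beta q_+q_-<2$. Let $\rho\in\cN$ with $\eps^2|\rho|<1$, and let $\Omega\ne\emptyset$ be bounded and open. If $\bN_L/|L\Omega|\to\rho$ and $Q(\bN_L)$ stays bounded as $L\to\infty$, then
$$s_\eps(\rho)=\lim_{L\to\infty}\frac{\log Z_\eps(\bN_L,L\Omega)}{|L\Omega|}$$
exists and is finite. It is concave in $\rho$, and does not depend on $\Omega$ or on the sequence. For point ions
\begin{equation}\label{scal}
v\,s_0(\rho/v)=s_0(\rho)+(\bh\cdot\rho)\log v,\qquad\text{so that}\qquad\beta p_0=\bh\cdot\rho .
\end{equation}
If $\beta q_+q_-\ge2$, then $Z_0(\bN_L,L\Omega)=\infty$ for all large $L$.
\end{theorem}

Below the critical temperature the ions bind, and the bound states need not be neutral. A \emph{cluster} is an element of $\cM=\{0,1,2,\dots\}^n\setminus\{0\}$. Set
\begin{equation}\label{LP}
h(m)=1-\frac\beta4Q(m)^2,\qquad
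\Theta(\rho)=\max\Big\{\sum_{m\in\cM}c_mh(m):\ c_m\ge0,\ \sum_{m\in\cM}c_m\,m=\rho\Big\},
\end{equation}
where $c$ has finite support. The maximum is attained (Lemma \ref{prices}).

\begin{theorem}\label{T2}
For every $\beta>0$ and every $\rho\in\cN$,
$$\lim_{\eps\to0}\beta p_\eps(\rho)=\Theta(\rho).$$
Moreover,
$$s_\eps(\rho)=2\big(\Theta(\rho)-\bh\cdot\rho\big)\log\frac1\eps+\Theta_1(\rho)\log\log\frac1\eps+O(1)$$
for some $\Theta_1(\rho)\ge0$. If $\beta Q(m)Q(m')\ne-2$ for all clusters $m,m'$, then $\Theta_1=0$ and the term $O(1)$ converges.
\end{theorem}

Since $p_\eps(\rho)=\eps^{-2}p_1(\eps^2\rho)$, this is the equation of state of discs of fixed size at low density. The limit of the term $O(1)$ is given in (\ref{sstar}). It comes from an interacting gas whose point ions are the optimal clusters.

\begin{corollary}\label{C1}
Let $n=2$ and $(g_0,g_0')=(q_+,q_-)$. Let $(g_{j+1},g_{j+1}')$ be $(g_j-g_j',\,g_j')$ if $g_j\ge g_j'$, and $(g_j,\,g_j'-g_j)$ otherwise. If $k$ is the first index with $\beta g_kg_k'<2$, then
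$$\lim_{\eps\to0}\frac{\beta p_\eps(\rho)}{|\rho|}=\frac{g_k+g_k'}{q_++q_-}\Big(1-\frac\beta4g_kg_k'\Big).$$
\end{corollary}

Three examples show the possible behaviour.
\begin{description}
\item[a)] For charges $\pm1$ we recover the prediction of \cite{HH}.
\item[b)] For charges $3,-1$ the limit is successively $1-\frac{3\beta}4$, $\frac34(1-\frac\beta2)$, $\frac12(1-\frac\beta4)$ and $\frac14$, with breaks at $\beta=\frac23,1,2$. Such stepwise binding is known for counterions around one fixed charge \cite{BO}.
\item[c)] If $q_+/q_-$ is irrational there are infinitely many breaks, and the optimal clusters are charged at every temperature.
\end{description}

\begin{remark}
The breaks occur in the limit of zero density. We make no claim about phase transitions at positive density, or about screening.
\end{remark}

\subsection{Structure of the paper}
In Section \ref{lines} we write the energy as an average over random partitions of the plane. Section \ref{clusters} treats the program (\ref{LP}) and its dual, and derives Corollary \ref{C1} from Theorem \ref{T2}.

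In Section \ref{limit} we bound $Z_\eps$ from both sides by finite volume quantities. We then state an electrostatic inequality (Theorem \ref{T3}) and the coincidence of the two bounds (Theorem \ref{T4}), and deduce Theorems \ref{T1} and \ref{T2}. The remaining proofs are in Section \ref{proofs}.

Several ideas are borrowed. Averaging over partitions, followed by a low density limit in a fixed cell, is the method of Conlon, Lieb and Yau \cite{CLY} and of Graf and Schenker \cite{GS} for quantum matter in $\R^3$. Packing nearly neutral boxes with the help of Newton's theorem goes back to Lieb and Lebowitz \cite{LL}. Two-sided finite volume bounds are used for the one-component plasma in \cite{ArS}.

\subsection{Notations and standing assumptions}
\begin{enumerate}
\item Either $q_\pm>0$, or all $q_a$ vanish. We allow the second case because it arises for gases of clusters. When $\eps=0$ we assume $\beta q_+q_-<2$, unless stated otherwise.
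\item A configuration $X$ is a list of $N$ ions at distinct points. Its composition is $\bN$, and $Q=\sum e_i$, $S=\sum e_i^2$, $\omega=\sum e_i\delta_{x_i}$.
\item $r_k=\min\{1,\ \min_{j<k}|x_k-x_j|\}$ is the truncated distance from $x_k$ to the \emph{earlier} ions, with $r_1=1$.
\item $\int_{\bN,D}F$ denotes the right side of (\ref{Z}) with $F$ in place of $e^{-\beta H}$.
\item For $z\in(0,\infty)^n$ we write $z^m=\prod z_a^{m_a}$ and $\log z=(\log z_a)_a$. Also $m!=\prod m_a!$ and $u=\log(1/\eps)$.
\item $\chi$ is a smooth radial probability density supported in the unit disc, and $\chi_r=r^{-2}\chi(\cdot/r)$.
\end{enumerate}

\section{Review of Poisson lines and the Coulomb energy}\label{lines}
Let $(\cL_t)_{t>0}$ be an increasing family of stationary isotropic Poisson line processes with independent increments; see \cite{SW}. We normalize it so that $\cL_t$ misses a segment of length $r$ with probability $e^{-tr}$. It then misses a disc of radius $R$ with probability $e^{-\pi Rt}$, and it has the law of $t^{-1}\cL_1$.

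The lines cut the plane into bounded convex cells, and finitely many cells meet any bounded set. We write $\Delta\in\cL_t$ for a cell, and $\Delta_t(x)$ for the cell of $x$. Two points share a cell with probability $e^{-t|x-y|}$. Hence
\begin{equation}\label{A}
A(t)=A_X(t):=\sum_{i,j}e_ie_je^{-t|x_i-x_j|}=\E\sum_{\Delta\in\cL_t}Q(X\cap\Delta)^2\ge0 .
\end{equation}
Let $\gamma$ be Euler's constant. From $-\log r=\int_0^\infty(e^{-tr}-e^{-t})\,dt/t$ we get
\begin{equation}\label{Hrep}
2H=\lim_{R\to\infty}\Big[\int_0^R\frac{A(t)-Q^2e^{-t}}{t}\,dt-S(\log R+\gamma)\Big].
\end{equation}
For $\lambda>0$ we define a weakened energy, decreasing in $\lambda$, by
\begin{equation}\label{Hlam}
2H_\lambda=\lim_{R\to\infty}\Big[\int_0^R\frac{A(t)}{\lambda+t}\,dt-S(\log R+\gamma)\Big].
\end{equation}
Then
\begin{equation}\label{W}
H_\lambda-H=\frac12\iint W_\lambda(|x-y|)\,d\omega(x)\,d\omega(y),\qquad W_\lambda(r)=\log r+\int_0^\infty\frac{e^{-tr}}{\lambda+t}\,dt,
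\end{equation}
and $W_\lambda$ is continuous on $[0,\infty)$, with $W_\lambda(0)=-\log\lambda-\gamma$.

\begin{lemma}\label{dec}
Let $\lambda,\tau>0$, and let $X$ lie in a disc of radius $R\ge2$. Then
$$H_\lambda(X)\ge\E\sum_{\Delta\in\cL_\tau}H_{\lambda+\tau}(X\cap\Delta),\qquad
H(X)\ge\E\sum_{\Delta\in\cL_\tau}H_{\tau}(X\cap\Delta)-C_\tau Q^2\log R .$$
\end{lemma}
\begin{proof}
We have $A_X(\tau+t)=\E\sum_{\Delta\in\cL_\tau}A_{X\cap\Delta}(t)$. Insert this in the part $t>\tau$ of (\ref{Hlam}) and of (\ref{Hrep}). For $t<\tau$ use $A(t)\ge Q^2e^{-\pi Rt}\ge0$, which follows from (\ref{A}).
\end{proof}

Let $d_k(t)$ be the probability that $\Delta_t(x_k)$ contains an earlier ion, and let $d=\sum_kd_k$. The expected number of occupied cells of $\cL_t$ is $N-d(t)$.

\begin{lemma}\label{count}
There is an absolute constant $C$ such that
$$\int_1^\infty\big|d_k(t)-1_{\{t<1/r_k\}}\big|\,\frac{dt}t\le C .$$
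\end{lemma}
\begin{proof}
If $1\le t<1/r_k$, some earlier ion is at distance $r_k$ from $x_k$, so $1-d_k(t)\le tr_k$.

Next take the four lines bounding a square of side $r_k/2$ centred at $x_k$, and a small neighbourhood of each in the space of lines. If $\cL_t$ has a line in each neighbourhood, then $\Delta_t(x_k)$ lies in the open disc of radius $r_k$ about $x_k$. By scaling, $d_k(t)\le4e^{-ctr_k}$. The two bounds give the claim.
\end{proof}

\section{Clusters of Ions}\label{clusters}
If $m=m_1+\dots+m_k$, then
\begin{equation}\label{split}
\sum_jh(m_j)-h(m)=k-1+\frac\beta2\sum_{i<j}Q(m_i)Q(m_j).
\end{equation}
The last sum is controlled by the following lemma.

\begin{lemma}\label{greedy}
Let $g,g'\ge0$ and $e_1,\dots,e_k\in[-g',g]$. These numbers can be ordered so that their partial sums stay in $[-g',g]$ up to some index, and move strictly away from $0$ after it. Moreover
$$-\sum_{i<j}e_ie_j\le(k-1)gg',$$
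with strict inequality if $k\ge3$ and $gg'>0$.
\end{lemma}
\begin{proof}
Let $\theta$ be the current partial sum. Append an unused $e$ with $\theta e\le0$, as long as there is one. Then $\theta$ stays in $[-g',g]$. The first step contributes $0$ to the left side, and each later step contributes $-\theta e\le gg'$. When no such $e$ is left, the remaining numbers have the sign of $\theta$ and contribute negative amounts.

If $gg'>0$, a step which contributes exactly $gg'$ leaves $\theta=g-g'\in(-g',g)$. The next step then contributes less.
\end{proof}

\subsection{The dual program}
\begin{definition}\label{defp}
For $\mu\in\R^n$ let $\sigma(m)=\mu\cdot m-h(m)$ and $\cA=\{m\in\cM:\sigma(m)=0\}$. For $m\in\cA$, let $1+\deg m$ be the largest number of terms in a representation of $m$ as a sum of elements of $\cA$. A pair $\mu,\kappa\in\R^n$ is a \emph{price system} if
\begin{description}
\item[i)] $\cA$ is finite and nonempty, and $\sigma(m)\ge c_0|m|$ on $\cM\setminus\cA$ for some $c_0>0$;
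\item[ii)] $\kappa\cdot m\ge\deg m$ for all $m\in\cA$.
\end{description}
We then put $\cB=\{m\in\cA:\kappa\cdot m=\deg m\}$, $M=\max_{\cA}|m|$ and $\nu=2(\mu-\bh)$.
\end{definition}

If $\beta q_+q_-<2$, then $(\bh,0)$ is a price system, with $\nu=0$. Indeed, (\ref{split}) and Lemma \ref{greedy} give $\sigma(m)\ge(1-\beta q_+q_-/2)(|m|-1)$, so $\cA$ consists of the single ions.

\begin{lemma}\label{prices}
Let $\beta>0$ and $\rho\in\cN$. The maximum in (\ref{LP}) is attained, and there is a price system with the following properties.
\begin{description}
\item[a)] $\mu\cdot\rho=\Theta(\rho)$, and $\rho=\sum_{m\in\cB}c_m\,m$ with all $c_m>0$.
\item[b)] $\deg\le1$ on $\cA$. If $\deg m=1$, then $m=m'+m''$ with $\beta Q(m')Q(m'')=-2$.
\item[c)] $\beta Q(m)Q(m')>-2$ for all $m,m'\in\cB$.
\end{description}
\end{lemma}
\begin{proof}
The closed cone $\overline\cN$ is generated by the uncharged single ions, together with one vector for each pair of species of opposite signs. Each generator is a positive combination of at most two clusters with $h>0$. For a pair with rational ratio, take a neutral cluster. For a pair with irrational ratio, take two clusters of these species with small charges of opposite signs.

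Let $\cM_0$ consist of these clusters and the single ions. The set
$$\mathcal K=\{\mu:\ \sigma\ge0\text{ on }\cM_0,\ \mu\cdot\rho\le|\rho|\}$$
is compact, and there is $c>0$ with $\mu\cdot x\ge c|x|$ for $\mu\in\mathcal K$ and $x\in\overline\cN$. Any $m$ becomes neutral after adding an amount $O(|Q(m)|)$ of one species. Hence, uniformly on $\mathcal K$,
$$\sigma(m)\ge c|m|-C|Q(m)|+\frac\beta4Q(m)^2-1\ge\frac c2|m|\qquad\text{for }|m|>M_0,$$
where we take $M_0\ge\max_{\cM_0}|m|$.

Restrict (\ref{LP}) to $|m|\le M_0$. The dual program minimizes $\mu\cdot\rho$ subject to $\sigma(m)\ge0$ for these $m$. The vector $(1,\dots,1)$ is feasible, so a minimizer $\mu$ lies in $\mathcal K$, and it therefore satisfies (i). In particular $\sigma\ge0$ on all of $\cM$. By duality, $\Theta(\rho)=\mu\cdot\rho$, and the maximum is attained by some $c$ supported in $\cA$.

Now maximize $\sum c_m\deg m$ over $c\ge0$ supported in $\cA$ with $\sum c_mm=\rho$. By the Goldman--Tucker theorem \cite{GT}, a solvable finite linear program has primal and dual solutions for which a primal variable is positive exactly when its dual constraint is an equality. This gives $\kappa$, (ii) and (a).

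For $m,m'\in\cA$, (\ref{split}) gives $0\le\sigma(m+m')=1+\frac\beta2Q(m)Q(m')$. By (\ref{split}) and Lemma \ref{greedy}, a sum of three or more elements of $\cA$ then has $\sigma>0$. This proves (b). If (c) failed, then $m+m'\in\cA$ and $\deg(m+m')>\deg m+\deg m'=\kappa\cdot(m+m')$, contrary to (ii).
\end{proof}

\subsection{Two species}
We compute $\Theta$ for $n=2$, so that Corollary \ref{C1} follows from Theorem \ref{T2}. The function $\Theta$ is convex in $\beta$, hence continuous, and the claimed formula is right continuous. So we may assume $\beta g_jg_j'>2$ for all $j<k$.

Let $m_0$ be the positive ion and $m_0'$ the negative one. At step $j$ replace $m_j$ by $m_j+m_j'$ if $g_j\ge g_j'$, and replace $m_j'$ by $m_j+m_j'$ otherwise. Then $Q(m_j)=g_j$ and $Q(m_j')=-g_j'$.

By induction, every cluster is a nonnegative integer combination of $(m_k,m_k')$, or of one of the pairs $(m_j,m_{j+1})$, $(m_j',m_{j+1}')$ with $j<k$. If such a combination has at least two terms, splitting it into these terms increases $\sum h$, by (\ref{split}) and Lemma \ref{greedy}. So a maximizer uses only the clusters $m_j,m_j'$ with $j\le k$.

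We claim that it uses only $m_k$ and $m_k'$. This is clear if $k=0$ or if it uses only neutral clusters. Otherwise it uses charges of both signs. Let $m_i$ and $m_j'$ be any two clusters that it uses. Suppose that the last step changed $m$; the other case is symmetric.

If $i<k$, then $\beta g_ig_j'\ge\beta g_{k-1}g_{k-1}'>2$, and merging $m_i$ with $m_j'$ increases $\sum h$. So $i=k$. If $m_j'\ne m_k'$, take $j$ to be the last index at which this cluster occurs. Then $j<k-1$ and $m_{j+1}'=m_j+m_j'$. Replacing $m_k,m_j'$ by $m_k-m_j,\ m_{j+1}'$ increases $\sum h$ by $\frac\beta2g_j(g_{j+1}'+g_k)>0$. This proves the claim.

The vector $g_j'm_j+g_jm_j'$ does not depend on $j$. Hence $\rho=\frac{|\rho|}{q_++q_-}(g_k'm_k+g_km_k')$. Finally
$$g_k'h(m_k)+g_kh(m_k')=(g_k+g_k')\Big(1-\frac\beta4g_kg_k'\Big),$$
which gives the formula.

\section{The Thermodynamic Limit}\label{limit}
For a bounded measurable set $D$, $0<\lambda\le1$ and $z\in(0,\infty)^n$, let
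$$\Xi(D,\lambda)=\sum_{\bN}z^{\bN}\int_{\bN,D}e^{-\beta H_\lambda}\ \ge1 .$$
No neutrality is imposed in this sum. Given a price system, put $z^\eps_a=z_a\eps^{\nu_a}u^{-\kappa_a}$. The next lemma is proved in Section \ref{proofs}, independently of Lemmas \ref{upper} and \ref{lower}.

\begin{lemma}\label{stab}
For fixed $\eps$ and $z$ we have $\log\Xi(D,\lambda)\le C|D|$, with $C$ independent of $D$ and $\lambda$. For the activities $z^\eps$, the constant can be taken independent of small $\eps>0$.
\end{lemma}

Define
$$\Pi(\lambda,\tau)=\E\,\frac{\log\Xi(\Delta_\tau(0),\lambda)}{|\Delta_\tau(0)|},\qquad P(z)=P_\eps(z)=\inf_{0<\tau\le1}\Pi(\tau,\tau).$$

\begin{lemma}\label{upper}
If $t>0$ and $\lambda+t\le1$, then $\Pi(\lambda,\tau)\le\Pi(\lambda+t,\tau+t)$. If $\bN_L/|L\Omega|\to\rho$ and $Q(\bN_L)$ is bounded, then
$$\limsup_{L\to\infty}|L\Omega|^{-1}\log Z_\eps(\bN_L,L\Omega)\le P(z)-\rho\cdot\log z .$$
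\end{lemma}
\begin{proof}
For a random function $F$, H\"older's inequality gives $\log\int e^{\E F}\le\E\log\int e^F$. Apply it to Lemma \ref{dec}, and drop the hard core between different cells. This yields
$$\log\Xi(D,\lambda)\le\E\sum_{\Delta\in\cL_t}\log\Xi(\Delta\cap D,\lambda+t).$$
Take $D=\Delta_\tau(0)$ and use the independent lines $\cL_{\tau+t}\setminus\cL_\tau$. The sum is then the integral over $D$ of
$$\psi(x)=\log\Xi(\Delta_{\tau+t}(x),\lambda+t)/|\Delta_{\tau+t}(x)| .$$
By stationarity, shifting $x$ to the origin, the average of $\psi$ over $\Delta_\tau(0)$ has the same expectation as $\psi(0)$. This is the first claim.

With $D=L\Omega$ we get in the same way
$$\log\big(z^{\bN_L}Z_\eps(\bN_L,D)\big)\le O(\log L)+\int_D\E\,\frac{\log\Xi(\Delta_\tau(x)\cap D,\tau)}{|\Delta_\tau(x)\cap D|}\,dx .$$
By Lemma \ref{stab}, the integrand differs from $\Pi(\tau,\tau)$ by at most $C\,\mathbb P(\Delta_\tau(x)\not\subset D)$. The integral of this probability is $o(|D|)$, since $\Omega$ is open.
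\end{proof}

For the lower bound we fix a number $\bar q\ge\max|q_a|$ and a large absolute constant $C_0$.

\begin{definition}\label{tile}
A \emph{tile} is a triple $T=(\bN,\ell,r)$ with $|Q(\bN)|\le\bar q$ and $\eps<2r<\ell$, for which
$$w(T)=\log\int_{\bN,(r,\ell-r)^2}\exp\Big(-\beta\Big[H+C_0\ell^2\|\omega*\chi_r\|_2^2+C_0\bar q^2(1+|\log\ell|)\Big]\Big)>-\infty .$$
A \emph{pattern} is a finite set of tiles with weights $c_T>0$, such that $\sum c_T\ell_T^2<1$ and, for every $\ell$,
$$\sum_{T:\ \ell_T=\ell}c_TQ(\bN_T)=0 .$$
Its density is $\sum c_T\bN_T$ and its value is $\sum c_Tw(T)$. Let $s(\rho)$ be the supremum of the values of the patterns with density $\rho$.
\end{definition}

We have $w(T)<\infty$ by (\ref{W}) and Lemma \ref{stab}. A convex combination of patterns is a pattern, so $s$ is concave. It equals $-\infty$ outside $\overline\cN$. Tiles with one ion and side $\ell\in(\eps,|\rho|^{-1/2})$ show that $s(\rho)>-\infty$ if $\rho\in\cN$ and $\eps^2|\rho|<1$.

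\begin{lemma}\label{lower}
If $\bN_L/|L\Omega|\to\rho\in\cN$ and $Q(\bN_L)$ is bounded, then
$$\liminf_{L\to\infty}|L\Omega|^{-1}\log Z_\eps(\bN_L,L\Omega)\ge s(\rho).$$
\end{lemma}
\begin{proof}
Fix a pattern of density $\rho$ and a small $\delta>0$. Take $\lfloor(1-\delta)c_T|L\Omega|\rfloor$ copies of each tile, and sort them into classes by their side. The ions left over have composition $(\delta\rho+o(1))|L\Omega|\ge0$. Put each of them in a tile of its own, with $\ell=2\eps+3$ and $r=\eps+1$. These tiles form one more class. Every class has bounded total charge.

Order each class by Lemma \ref{greedy}. The partial sums $\theta_j$ of the charges of its tiles are $O(1)$, and $|\theta_j|\le\bar q$ with $O(1)$ exceptions. For small $\delta$, the fraction of $|L\Omega|$ taken by all tiles has a limit less than $1$. So we can assign to each class finitely many squares in $\Omega$, all disjoint, whose dilates have more than enough area. We lay the tiles in these dilates row by row, in alternating directions. Consecutive tiles of a class then share a side, with $O(1)$ exceptions.

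Let $X_j$ be the configuration in the $j$th tile, $K_j$ its square, and $f_j$ its charge measure smeared as in Definition \ref{tile}. Then $f_j$ is supported in $K_j$, and the hard core condition holds between different tiles. Put
$$\cD(f)=-\frac12\iint\log|x-y|\,f(x)f(y)\,dx\,dy,\qquad f=\sum_jf_j .$$
By Newton's theorem, $H=\sum_jH(X_j)+\cD(f)-\sum_j\cD(f_j)$. Writing $\log|x-y|=\log\ell_j+\log(|x-y|/\ell_j)$ and using Cauchy--Schwarz, we get
$$-\cD(f_j)\le C\ell_j^2\|f_j\|_2^2+\bar q^2|\log\ell_j| .$$

It remains to bound $\cD(f)$. Let $\psi_j$ be the uniform probability density on $K_j$. Summation by parts in each class gives $f=f'+f''$, with
$$f'=\sum_j\big(f_j-Q(X_j)\psi_j\big)+{\sum_j}'\theta_j(\psi_j-\psi_{j+1}).$$
The last sum omits the exceptional indices and the last index of each class. Thus $f''$ is a combination of $O(1)$ functions $\psi_j$ with bounded coefficients. The Poincar\'e inequality, on single squares and on pairs of adjacent squares, gives
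$$\Big|\int f'\varphi\Big|^2\le C\sum_j\big(\ell_j^2\|f_j\|_2^2+\bar q^2\big)\int|\nabla\varphi|^2 .$$
Since $\int f'=0$, we may take for $\varphi$ the potential of $f'$. We obtain $\cD(f')\le C\sum_j(\ell_j^2\|f_j\|_2^2+\bar q^2)$.

The form $\cD(f)+\frac12(\int f)^2\log R$ is nonnegative on functions supported in a disc of radius $R$. With $R$ of order $L$, this gives $\cD(f)\le2\cD(f')+O(\log L)$. All constants $C$ in this proof are absolute, and they determine $C_0$. We conclude that
$$\log Z_\eps(\bN_L,L\Omega)\ge\sum_jw(T_j)-O(\log L).$$
Let $L\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Objectives}
By Lemmas \ref{upper} and \ref{lower},
\begin{equation}\label{weak}
s(\rho)\le P(z)-\rho\cdot\log z\qquad(\rho\in\cN).
\end{equation}
We need an inequality which gives Lemma \ref{stab}, and we need equality in (\ref{weak}) for a suitable $z$. The limit $s_\eps$ is then both a supremum and an infimum of finite volume quantities. This will let us study $\eps\to0$ with a fixed number of ions.

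\subsection{Main results}
\begin{theorem}\label{T3}
\emph{a)} Every configuration satisfies
$$H_1\ge q_+q_-\sum_k\log r_k-CN,$$
where $C$ depends only on $q_\pm$. If $Q=0$, the same holds for $H$.

\emph{b)} For every price system there are $\alpha,C,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, $1\le\tau\le1/\eps$, and
$$\phi(r)=r^{-2}\max\{r^\alpha,\ (\eps/r)^\alpha,\ 1/u\}.$$
If all distances in $X$ are at least $\eps$, then
\begin{equation}\label{master}
\eps^{\nu\cdot\bN}u^{-b}\,e^{-\beta H_1}\le C^N\prod_k\Big[\phi(r_k)\,\tau^{-c_0}\max\{1,\tau r_k\}^{c_0M}\Big]
\end{equation}
with $b=\kappa\cdot\bN$. If $\bN\in\cA$, this also holds with $b=\deg\bN$.
\end{theorem}

The point of (b) is that $\int_\eps^1\phi(r)\,r\,dr\le1+2/\alpha$, uniformly in $\eps$.

\begin{theorem}\label{T4}
For every $z$ we have $P(z)\le\sup_\rho\,[s(\rho)+\rho\cdot\log z]$.
\end{theorem}

Now take the price system of Lemma \ref{prices}. The \emph{cluster gas} is the gas of point ions with species $m\in\cB$ and charges $Q(m)$. By parts (a) and (c) of that lemma, it satisfies our standing assumptions. We mark its quantities by a superscript $\cB$, and use one value of $\bar q$ for both gases.

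\begin{proposition}\label{P1}
Every sequence $\eps\to0$ has a subsequence along which the following holds, with some $\zeta\in(0,\infty)^\cB$. For every $\bN$, every bounded open convex $D$, and every continuous $F\ge0$ on $\overline D^N$ which depends only on $\omega$,
$$\eps^{\nu\cdot\bN}u^{-\kappa\cdot\bN}\int_{\bN,D}Fe^{-\beta H}\ \longrightarrow\sum_{\bK:\ \sum_{\cB}K_mm=\bN}\zeta^{\bK}\int^{\cB}_{\bK,D}Fe^{-\beta H}.$$
If $\deg=0$ on $\cB$, then $\zeta$ does not depend on the subsequence.
\end{proposition}

We now deduce the theorems of the Introduction.

\begin{proof}[Proof of Theorem \ref{T1}]
The point $\rho$ is in the relative interior of $\{s>-\infty\}$, and $s(\rho)<\infty$ by (\ref{weak}). So $s$ has a supergradient at $\rho$, which we write as $-\log z$. Theorem \ref{T4} gives $P(z)\le s(\rho)+\rho\cdot\log z$. By Lemmas \ref{upper} and \ref{lower}, the limit exists and equals $s(\rho)$.

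Formula (\ref{scal}) follows from $Z_0(\bN,\sqrt v\,D)=v^{\bh\cdot\bN+\beta Q^2/4}Z_0(\bN,D)$. If $\beta q_+q_-\ge2$, the integral diverges as an ion of charge $q_+$ approaches one of charge $-q_-$ while all other ions stay apart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We work along a subsequence from Proposition \ref{P1}. Define
\begin{equation}\label{sstar}
s_*(\rho')=\sup\Big\{s_0^\cB(c)+c\cdot\log\zeta:\ c\in\cN^\cB,\ \sum_{m\in\cB}c_m\,m=\rho'\Big\}.
\end{equation}
This function is concave, and bounded above by (\ref{weak}). It is finite exactly on a linear image of $\cN^\cB$. That image is a relatively open cone, and it contains $\rho$ by Lemma \ref{prices}(a). We claim that for $\rho'=\rho/v$, $v>0$,
\begin{equation}\label{conv}
s_\eps(\rho')-(\nu\cdot\rho')\,u-(\kappa\cdot\rho')\log u\longrightarrow s_*(\rho').
\end{equation}

For the lower bound, take $c$ as in (\ref{sstar}) and a pattern of the cluster gas with density $c$. Replace each tile $T=(\bK,\ell,r)$ by $T'=(\bN,\ell,r)$, where $\bN=\sum K_mm$. Proposition \ref{P1} gives
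$$\liminf\big[w(T')-(\nu\cdot\bN)u-(\kappa\cdot\bN)\log u\big]\ge w^\cB(T)+\bK\cdot\log\zeta .$$
For small $\eps$ the tiles $T'$ form a pattern of density $\rho'$. So the lower limit in (\ref{conv}) is at least $s_*(\rho')$.

For the upper bound, let $-\log z$ be a supergradient of $s_*$ at $\rho'$, and put $y_m=\zeta_mz^m$. Fix $\tau$ and a cell $\Delta$. By (\ref{W}) and Proposition \ref{P1}, the series $\Xi(\Delta,\tau)$ with activities $z^\eps$ converges term by term to $\Xi^\cB(\Delta,\tau)$ with activities $y$. Lemma \ref{stab}, applied to $2z$, bounds its terms by $C2^{-N}$. So the sums converge.

By the same lemma and bounded convergence, $\Pi(\tau,\tau)\to\Pi^\cB(\tau,\tau)$. Therefore
$$\limsup P_\eps(z^\eps)\le P^\cB(y)\le\sup_{c\in\cN^\cB}\big[s_0^\cB(c)+c\cdot\log y\big]=s_*(\rho')+\rho'\cdot\log z .$$
Here we used Theorem \ref{T4} for the cluster gas, and concavity to restrict the supremum to $\cN^\cB$. Inequality (\ref{weak}) at $z^\eps$ completes the proof of (\ref{conv}).

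Since $\cB\subset\cA$, every decomposition $\rho=\sum_\cB c_mm$ has $\sum c_mh(m)=\mu\cdot\rho=\Theta(\rho)$. So (\ref{conv}), and (\ref{scal}) for the cluster gas, give
$$v\,s_\eps(\rho/v)-(\nu\cdot\rho)\,u-(\kappa\cdot\rho)\log u\longrightarrow s_*(\rho)+\Theta(\rho)\log v .$$
The left side is concave in $v$. Hence its one-sided derivatives at $v=1$ tend to $\Theta(\rho)$. Every sequence has such a subsequence, so the limit of the pressure and the expansion follow, with $\Theta_1(\rho)=\kappa\cdot\rho=\sum_\cB c_m\deg m$. The last assertion follows from Lemma \ref{prices}(b) and the last sentence of Proposition \ref{P1}.
\end{proof}

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem \ref{T3}]
By (\ref{Hlam}), $2H_1=\int_0^\infty(A-S)(1+t)^{-1}dt-\gamma S$. Recall that $A\ge0$. So if $\frac12(A-S)\ge G$ on $[1,\infty)$ and $|G|\le CN$, then
\begin{equation}\label{basic}
H_1\ge\int_1^\infty G(t)\,\frac{dt}t-CN .
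\end{equation}
Lemma \ref{greedy}, applied in each occupied cell, gives
\begin{equation}\label{fine}
\tfrac12(A(t)-S)\ge-q_+q_-\,d(t).
\end{equation}
With Lemma \ref{count} this proves the inequality in (a). If $Q=0$, then $H\ge H_1$ by (\ref{Hrep}).

For (b), let $m_\Delta$ be the composition of an occupied cell $\Delta$. Call the cell \emph{bad} if $m_\Delta\notin\cA$. Let $B_t$ be the number of ions in bad cells of $\cL_t$, and put $I=\int_1^{1/\eps}\E B_t\,dt/t$. By (\ref{A}) and Definition \ref{defp},
$$\frac\beta2(A(t)-S)=2\,\E\sum_{\Delta}\sigma(m_\Delta)-2d(t)-\nu\cdot\bN\ \ge\ 2c_0\E B_t-2d(t)-\nu\cdot\bN .$$
Use this in (\ref{basic}) for $t\le1/\eps$, and use (\ref{fine}) for $t>1/\eps$. Since $r_k\ge\eps$, Lemma \ref{count} gives
\begin{equation}\label{m0}
\beta H_1+(\nu\cdot\bN)\,u\ge2\sum_k\log r_k+2c_0I-CN .
\end{equation}
We bound $I$ from below in two ways.

First, a cell which is not bad holds at most $M$ ions. So $\E B_t\ge N-M(N-d(t))$. Integrating over $[1,\tau]$ and using Lemma \ref{count}, we get
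\begin{equation}\label{m1}
I\ge\sum_k\big[\log\tau-M\log\max\{1,\tau r_k\}\big]-CN .
\end{equation}

Second, let $t\le t'$, and suppose that an occupied cell $\Delta\in\cL_t$ contains $j$ occupied cells of $\cL_{t'}$. There are three cases.
\begin{itemize}
\item If $\Delta$ is bad, then $j-1\le|m_\Delta|$.
\item If $\Delta$ is not bad but one of these $j$ cells is, then $j-1\le M$.
\item Otherwise $j-1\le\deg m_\Delta$.
\end{itemize}
By Definition \ref{defp}(ii), the sum of $\deg m_\Delta$ over the cells which are not bad is at most $\kappa\cdot\bN+|\kappa|B_t$. If $\bN\in\cA$, this sum is at most $\deg\bN$ when $B_t=0$, and at most $M$ in any case. Summing over $\Delta$ and taking expectations, we find for either choice of $b$ that
$$d(t)-d(t')\le b+C_1(\E B_t+\E B_{t'}),\qquad C_1=1+M+|\kappa| .$$
Let $\alpha=c_0/C_1$, and let $\eps$ be so small that $1\le u^{1/\alpha}\le\eps^{-1/2}$. Put $t'=1/(\eps t)$, and integrate against $\alpha\,dt/t$ over $[1,u^{1/\alpha}]$. Lemma \ref{count} gives
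\begin{equation}\label{m2}
c_0I+b\log u\ge\sum_k\min\Big\{\alpha\log\frac1{r_k},\ \alpha\log\frac{r_k}\eps,\ \log u\Big\}-CN .
\end{equation}
In (\ref{m0}), estimate one half of $2c_0I$ by (\ref{m1}) and the other half by (\ref{m2}). This is (\ref{master}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{stab}]
Since $H_\lambda\ge H_1$, we may take $\lambda=1$. For fixed $\eps>0$, Theorem \ref{T3}(a) gives $H_1\ge-C_\eps N$, which is enough.

For the activities $z^\eps$, integrate (\ref{master}) over $x_N,x_{N-1},\dots,x_1$, in this order. Where $r_k\ge1/\tau$, the $k$th factor is at most $\tau^{2+c_0M}$. The region $r_k<1/\tau$ is covered by discs about the $k-1$ earlier ions, and it contributes at most $C(k-1)\tau^{-c_0}$. Fix $\tau$ large, depending on $z$ but not on $\eps$. Since $\sum_{|\bN|=N}z^\bN/\bN!=|z|^N/N!$, we obtain
$$\Xi(D,1)\le\sum_{N\ge0}\frac1{N!}\prod_{k=0}^{N-1}\Big(C'|D|+\frac k2\Big)=2^{2C'|D|}.$$
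For point ions, apply this to the price system $(\bh,0)$ and let $\eps\to0$ by monotone convergence.
\end{proof}

The proof of Theorem \ref{T4} needs a lemma which controls the long range part of the energy. For $L\ge2$ put
$$V=H_{1/L}-H_{2/L}\ge0,\qquad \tilde H=H+\tfrac12Q^2\log L\ge H .$$

\begin{lemma}\label{low}
Let $D$ be bounded and $\eta>0$. There is $C=C(D,\eta)$ such that every configuration in $LD$ satisfies
$$Q^2+L^2\|\omega*\chi_{\eta L}\|_2^2\le CV,\qquad \tilde H\le H_{1/L}+CV .$$
\end{lemma}
\begin{proof}
We have $H_{\lambda/L}(LX)=H_\lambda(X)+\frac S2\log L$ and $\tilde H(LX)=H(X)+\frac S2\log L$. So by scaling it suffices to prove the inequalities with $L=1$. Then
$$2V=\int_0^\infty\frac{A(t)\,dt}{(1+t)(2+t)},\qquad A(t)=\int_{\R^2}\frac{t\,|\hat\omega(\xi)|^2}{2\pi(t^2+|\xi|^2)^{3/2}}\,d\xi .$$
It follows that $\int|\hat\omega|^2(1+|\xi|)^{-3}d\xi\le CV$. Hence $f=\omega*\chi_\eta$ satisfies $\|f\|_2^2\le CV$. The support of $f$ lies in a fixed bounded set, so also $Q^2\le CV$.

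For the same reason, $\hat\omega=\hat f/\hat\chi_\eta$ and its first two derivatives are $O(\sqrt V)$ on a small disc $|\xi|\le\xi_0$. Since $|\hat\omega|^2$ is even, $|\hat\omega|^2\le Q^2+CV|\xi|^2$ on that disc. The kernel in the formula for $A$ has integral $1$. Splitting the integral at $|\xi|=\xi_0$ therefore gives $A(t)\le Q^2+CtV$. Now
$$2(H-H_1)=\int_0^\infty\Big[\frac{A(t)}{1+t}-Q^2e^{-t}\Big]\frac{dt}t .$$
The part $t\le1$ is at most $CV$ by the bounds just proved. The part $t\ge1$ is at most $6V$, because $1/t\le3/(2+t)$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We build a tile out of the cells of one realization of the lines.

\emph{Step 1: choice of the cells.} By Lemma \ref{upper}, $\Pi(\tau,\tau)$ decreases to $P=P(z)$ as $\tau\to0$. For $\tau<\tau'\le\frac12$ we also have
$$\Pi(\tau,\tau)\le\Pi(2\tau,\tau)\le\Pi(\tau'+\tau,\tau').$$
As $\tau\to0$, the right side tends to $\Pi(\tau',\tau')$ by dominated convergence. Letting $\tau'\to0$, we get
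\begin{equation}\label{gap}
\Pi(2\tau,\tau)-\Pi(\tau,\tau)\to0 .
\end{equation}

Fix $\delta\in(0,1)$. With sums over the cells of $\cL_1$ contained in $[0,R]^2$, let
$$Y_L=\sum_\Delta\log\Xi(L\Delta,1/L),\qquad \Gamma_L=\sum_\Delta\log\frac{\Xi(L\Delta,2/L)}{\Xi(L\Delta,1/L)} .$$
All terms are nonnegative, and $Y_L\le CR^2L^2$ by Lemma \ref{stab}. The expected fraction of $[0,R]^2$ not covered by these cells tends to $0$ as $R\to\infty$. So, by the same lemma, we can fix $R$ with $\E Y_L\ge R^2L^2(P-\delta)$ for all $L$.

By (\ref{gap}), $\E\Gamma_L=o(L^2)$. Hence $\Gamma_L=o(L^2)$ almost surely along some sequence $L\to\infty$. By the reverse Fatou lemma, there are a realization and a further subsequence along which
$$Y_L\ge R^2L^2(P-2\delta),\qquad\Gamma_L=o(L^2).$$
Let $\Delta_1,\dots,\Delta_J$ be the cells of this realization contained in $[0,R]^2$. From now on, constants may depend on them.

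\emph{Step 2: choice of the compositions.} Consider the Gibbs measure defined by $\Xi(L\Delta_j,1/L)$. The mean of $e^{\beta V}$ under it is at most $e^{\Gamma_L}$, and the mean of $2^N$ is at most $e^{CL^2}$ by Lemma \ref{stab}. So with probability at least $\frac12$ we have both $\beta V\le\Gamma_L+1$ and $N\le C'L^2$. Hence some composition $\bN_j$ satisfies
\begin{equation}\label{choice}
z^{\bN_j}\int_{\bN_j,L\Delta_j}e^{-\beta H_{1/L}}\,1_{\{\beta V\le\Gamma_L+1\}}\ \ge\ \frac{\Xi(L\Delta_j,1/L)}{CL^{2n}} .
\end{equation}
By Lemma \ref{low}, the total charge $Q_*=\sum_jQ(\bN_j)$ is $o(L)$.

\emph{Step 3: separation.} Translate each $\Delta_j$ by $\delta y_j$, where $y_j$ is an interior point of $\Delta_j$. By convexity, the closure of the translate $\Delta_j'$ lies in the interior of $(1+\delta)\Delta_j$. So we can choose a small square $\Delta_0'$ and $\eta>0$ such that the $\eta$-neighbourhoods of $\Delta_0',\dots,\Delta_J'$ are disjoint and lie in $[0,(1+\delta)R]^2$. For $j\ge1$, let $X_j$ range over the configurations counted in (\ref{choice}), translated into $L\Delta_j'$.

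\emph{Step 4: neutralization.} If $Q_*=0$, let $X_0$ be empty. Otherwise take a species $a$ with $q_aQ_*<0$, and let $k$ be either $\lfloor|Q_*/q_a|\rfloor$ or the next integer. The two values of $Q_*+kq_a$ lie in $[-\bar q,\bar q]$, and $0$ is a convex combination of them.

Let $X_0$ consist of $k$ ions of species $a$, one in each of $k$ unit discs. We place the centres of these discs on a segment in $L\Delta_0'$, with spacing $cL/(k+1)$. Since $k=o(L)$, the spacing tends to infinity, and the hard core condition holds for large $L$. These ions carry the weight $(\pi z_a)^k=e^{o(L^2)}$.

Let $f_j$ be the charge measure of $X_j$ convolved with $\chi_{\eta L}$. Then $L^2\|f_0\|_2^2\le Ck^2=o(L^2)$, and
$$\tilde H(X_0)\le q_a^2\sum_{i<i'\le k}\log\frac{C(k+1)}{i'-i}+\frac{kq_a^2}2\log L=o(L^2).$$

\emph{Step 5: the tiles.} Let $X$ be the union of $X_0,\dots,X_J$. By Newton's theorem,
$$H(X)\le\tilde H(X)=\sum_j\tilde H(X_j)-\sum_{j<j'}\iint\log\frac{|x-y|}L\,f_j(x)f_{j'}(y)\,dx\,dy .$$
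Each double integral is $O(L^2\|f_j\|_2\|f_{j'}\|_2)$. By Lemma \ref{low} and Step 4, uniformly over our configurations,
$$H(X)\le\sum_{j\ge1}H_{1/L}(X_j)+o(L^2),\qquad L^2\Big\|\sum_jf_j\Big\|_2^2=o(L^2).$$
Take $\ell=(1+\delta)RL$ and $r=\eta L$. By (\ref{choice}), each choice of $k$ gives a tile with
$$w(T)+\bN_T\cdot\log z\ge Y_L-o(L^2).$$
Give these tiles weights of sum $(1-\delta)/\ell^2$, chosen so that the mean charge is zero. This is a pattern, and therefore
$$\sup_\rho\,[s(\rho)+\rho\cdot\log z]\ge\frac{1-\delta}{(1+\delta)^2}\,(P-2\delta).$$
Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
The number of ions is fixed and they stay in a bounded set. So $H-H_1$ is bounded by (\ref{W}), and we may use (\ref{master}), with $\tau=1$, for $H$.

\emph{One cluster.} For $m\in\cM$, consider the configurations of composition $m$ with $x_1=0$ and all mutual distances in $[1,R]$. Let $J_m(R)$ be the integral of $e^{-\beta H}$ over them, divided by $m!$. For a single ion, $J_m=1$. By scaling, the same integral with distances in $[\eps,r]$, multiplied by $\eps^{\nu\cdot m}$, equals $\eps^{2\sigma(m)}J_m(r/\eps)$.

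Taking $r=1$ and integrating (\ref{master}), we get for large $R$
$$J_m(R)\le C_mR^{2\sigma(m)}(\log R)^b,$$
with $b=\kappa\cdot m$, and also with $b=\deg m$ if $m\in\cA$. Set
$$\zeta_m(\eps)=\eps^{2\sigma(m)}u^{-\kappa\cdot m}J_m\big(1/(\eps u)\big).$$
Then $\zeta_m(\eps)=O(u^{-2\sigma(m)})$ off $\cA$, and $\zeta_m(\eps)=O(u^{\deg m-\kappa\cdot m})$ on $\cA$. So $\zeta_m(\eps)\to0$ for $m\notin\cB$, and $\zeta_m(\eps)$ is bounded for $m\in\cB$.

Let $m\in\cB$. If $\deg m=0$, then $\zeta_m(\eps)\to J_m(\infty)\in(0,\infty)$. If $\deg m=1$, write $m=m'+m''$ as in Lemma \ref{prices}(b). Two groups of bounded diameter, with compositions $m'$ and $m''$, at a large distance $t$ have $e^{-\beta H}\ge ct^{-2}$. So $J_m(R)\ge c\log R$, and $\zeta_m(\eps)$ is bounded away from $0$. We pass to a subsequence along which $\zeta_m(\eps)\to\zeta_m\in(0,\infty)$ for all $m\in\cB$.

\emph{Several clusters.} Fix $\delta\in(0,\frac12)$. Suppose that no $r_k$ lies in $[1/(Nu),2\delta]$. Link each ion with $r_k<1/(Nu)$ to its nearest earlier ion. The resulting groups have diameter less than $1/u$, and their first ions are more than $2\delta$ apart. So for small $\eps$ no mutual distance lies in $(1/u,\delta)$.

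By (\ref{master}), the configurations with some mutual distance in $(1/u,\delta)$ therefore contribute at most
$$C\int_{1/(Nu)}^{2\delta}\phi(r)\,r\,dr\le C\delta^\alpha+o(1)$$
to the left side of the asserted limit.

Every other configuration has a unique partition into groups of diameter at most $1/u$, at mutual distances at least $\delta$. Fix such a partition of the labels, with compositions $m_1,\dots,m_J$. Use as variables the position $y_j$ of the first ion of each group, and the relative positions inside the groups. After normalization, the internal Boltzmann factors integrate to $\prod_jm_j!\,\zeta_{m_j}(\eps)$.

The rest of the integrand, including the indicator of the domain, is bounded. For almost every $y$ it converges, uniformly in the relative positions, to
$$Fe^{-\beta H}\,1_{\{y\in D^J\}}\prod_{j<j'}1_{\{|y_j-y_{j'}|\ge\delta\}},$$
evaluated for point charges $Q(m_j)$ at the $y_j$. So only partitions with all $m_j\in\cB$ survive in the limit.

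There are $\bN!/(\bK!\prod_m(m!)^{K_m})$ partitions with $K_m$ groups of composition $m$ for each $m$. Summing over them gives the asserted right side, restricted to mutual distances at least $\delta$. Finally let $\delta\to0$ and use monotone convergence.
\end{proof}

\end{document}
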